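\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\sL}{\mathscr L}
\newcommand{\tL}{\widetilde{\mathscr L}}
\newcommand{\tD}{\widetilde D}
\newcommand{\trho}{\tilde\rho}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

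\title[The log extension theorem]{Lagrangian varieties at infinity and the log extension theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

In this paper we solve the \emph{log extension problem} for cotangent bundles of any dimension. We show that every algebraic Lagrangian subvariety becomes compact once we add to the cotangent bundle a suitable orbifold boundary, along which the symplectic form is logarithmic and nondegenerate. For curves in the plane this is due to Kontsevich \cite[\S3.4]{Ko}, and it underlies his conjectural correspondence between holonomic systems and Lagrangian cycles. We know of no general result in higher dimension.

Microlocal analysis seeks to describe holonomic systems on a manifold $X$ through the geometry of their Lagrangian supports in $T^*X$. For regular systems with conic support $\La$, Kashiwara and Vilonen \cite{KV} proved that the singularities of $\La$ of codimension three and higher can be disregarded. Their theorem is local on $\La$. However, the support is rarely compact, and a global theory must also control it at infinity. This matters most for the non-conic Lagrangians which record exponents and irregular singularities, such as spectral varieties of Higgs fields and the arithmetic supports of \cite{Ko,Bi}. In the generalized Riemann--Hilbert correspondence proposed by Kontsevich and Soibelman, this control is to come from log extensions \cite[\S1.3]{KS}. We use their term in the following sense.

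Let $(M,\omega)$ be a smooth connected complex symplectic variety of dimension $2n$. A \emph{Lagrangian subvariety} is a closed subvariety of pure dimension $n$ on whose smooth locus $\omega$ vanishes. It may be reducible and arbitrarily singular. An \emph{orbifold} is an irreducible smooth separated Deligne--Mumford stack with quasi-projective coarse space. A \emph{log extension} of $M$ is an orbifold $M_{\log}\supset M$ such that $D=M_{\log}\setminus M$ is a simple normal crossing divisor and $\omega$ extends to a nowhere degenerate section of $\Omega^2(\log D)$. Our main result is:

\begin{thm}\label{main}
Let $X$ be a smooth connected quasi-projective variety and $L\subset T^*X$ a Lagrangian subvariety. There is a log extension of $T^*X$ in which the closure of $L$ is compact.
\end{thm}

We also determine when one log extension serves for a whole family. Kontsevich divided plane curves into \emph{logarithmic families}, which can be recognized either by compactifications or by the growth of integrals. He predicted that such a notion exists in every dimension \cite[\S4.1]{Ko}.

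Let $S$ be an irreducible variety and $\sL\subset T^*X\times S$ a closed subvariety whose general fibre $L_t$ is Lagrangian. For general $t$, a vector $v\in T_tS$ gives a normal vector field along the smooth locus of $L_t$, which $\omega$ turns into a one-form $\kappa(v)$. We call a one-form on a variety \emph{logarithmic} if it is so on a normal crossing compactification of a resolution of that variety.

\begin{thm}\label{families}
The following conditions are equivalent.
\begin{enumerate}[\rm(i)]
\item For general $t$, all the forms $\kappa(v)$ on $L_t$ are logarithmic.
\item There is one log extension of $T^*X$ in which $L_t$ has compact closure for all $t$ in a dense Zariski open subset of $S$.
\end{enumerate}
\end{thm}

For a conic Lagrangian, the setting of \cite{KV}, more is true. Write $\lambda$ for the Liouville form. The \emph{conic limit} of $L$ is the limit of the dilates $tL$ as $t\to0$.

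\begin{thm}\label{conic}
Let $X$ be projective and let $\La\subset T^*X$ be a conic Lagrangian subvariety. There is a log extension $M_\La$ of $T^*X$, to which the dilations extend, with the following property. A Lagrangian subvariety $L$ whose conic limit lies in $\La$ has compact closure in $M_\La$ if and only if $\lambda|_L$ is logarithmic.
\end{thm}

These $L$ are the classical counterparts of regular holonomic systems with characteristic variety in $\La$. For systems singular along a normal crossing divisor one usually works in the logarithmic cotangent bundle. The space $M_\La$ takes over this role for an arbitrary $\La$, and it contains all of $T^*X$.

We next explain the method. A \emph{conformal compactification} of $M$ is a proper orbifold $P\supset M$ with simple normal crossing boundary $D$, together with an effective divisor $H$ supported on $D$, such that
\begin{equation}\label{conformal}
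\text{$\omega$ is a nowhere degenerate section of $\Omega^2_P(\log D)(H)$.}
\end{equation}
The Poisson structure $\omega^{-1}$ then extends to $P$, and $P\setminus H$ is a log extension. Cotangent bundles have conformal compactifications, so Theorem~\ref{main} follows from:

\begin{thm}\label{compactification}
Let $P$ be a conformal compactification of $M$ which is a smooth projective variety, and let $L\subset M$ be a Lagrangian subvariety. There is a conformal compactification $(P^\sharp,H^\sharp)$ of $M$, with a morphism $P^\sharp\to P$ extending the identity of $M$, such that the closure of $L$ is disjoint from $H^\sharp$.
\end{thm}

For $n=1$ one repeatedly blows up the points of $\bar L\cap H$. For $n>1$ this intersection has arbitrary singularities, and most blow-ups destroy \eqref{conformal}. The center must give each pair of conjugate coordinates the same total weight.

We find such centers as follows. A torus bundle over $P$ converts the logarithmic structure into a family of ordinary symplectic manifolds. We put the Lagrangian in generic position, as in \cite{KK}, and replace it by its direct image under a finite projection, as in \cite{KV}. The result is a finite list of symmetric tensors in $n$ variables. These tensors single out coordinates $x_j$ and weights $w_j$, and we give the conjugate coordinate $\xi_j$ the weight $1-w_j$. The center so obtained is independent of the projection (Theorem~\ref{comparison}), and blowing it up lowers an invariant which cannot decrease forever (Theorem~\ref{drop}).

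The choice of weights adapts to tensors the weighted resolution of Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{Mc}. The monomial part of the center follows Quek \cite{Q}, and the use of torus actions follows W{\l}odarczyk \cite{W}. Blow-ups of logarithmic contact manifolds were introduced by Neto \cite{N}. Weighted blow-ups of Poisson structures are studied in \cite{LMPZ}, and deformations of smooth Lagrangians in a given log symplectic manifold in \cite{R}.

All our results concern the supports. We do not quantize the log extensions, and we do not know whether their orbifold points can be avoided.

Here is the plan. Section~\ref{sec:conformal} passes from compactifications to families. Section~\ref{sec:gauges} introduces gauges, our language for weighted centers. Section~\ref{sec:reduction} carries out the reduction by finite projections and states the local theorems. The four theorems above are proved in Section~\ref{sec:main}. The results used there are established in Sections~\ref{sec:minimal}, \ref{sec:comparison} and~\ref{sec:persistence}. Section~\ref{sec:problems} lists open problems.

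\section{Conformal compactifications}\label{sec:conformal}

This section collects the elementary geometry of conformal compactifications. Local arguments on an orbifold are always made in analytic charts.

Let $\bar X$ be a smooth projective compactification of $X$ with simple normal crossing boundary. Let $P$ be the projective completion of its logarithmic cotangent bundle, and $H$ the divisor at infinity. Locally $\lambda=\sum\xi_i\vartheta_i$, where the $\vartheta_i$ form a basis of closed logarithmic one-forms. With $e=1/\xi_1$ and $\eta_i=\xi_i/\xi_1$ we have
\[
e\,\omega=-\frac{de}{e}\wedge\Bigl(\vartheta_1+\sum_{i>1}\eta_i\vartheta_i\Bigr)+\sum_{i>1}d\eta_i\wedge\vartheta_i .
\]
Hence $(P,H)$ is a conformal compactification of $T^*X$.

Now let $(P,H)$ be any conformal compactification. Write $D=D_1+\dots+D_R$ and $H=\sum h_iD_i$. The line bundles $\cO(D_i)$ define a principal bundle $\cP\to P$ for $T=(\C^\times)^R$. Their canonical sections define an equivariant map
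\[
p\colon\cP\to B=\C^R .
\]
Locally $\cP=U\times T$ and $p$ is given by $b_i=\tau_ie_i$, where $e_i$ is an equation of $D_i$. Thus $p$ is a submersion with fibres of dimension $2n$. Since $de_i/e_i=-d\tau_i/\tau_i$ as relative forms, $\Omega^1_{\cP/B}$ is the pull-back of $\Omega^1_P(\log D)$. Put $\hbar=\prod b_i^{h_i}$. Then \eqref{conformal} says precisely that
\begin{equation}\label{unfold}
\text{$\hbar\,\omega$ is a relative symplectic form on $\cP$ over $B$.}
\end{equation}

More generally, an \emph{unfolding} is a principal torus bundle over an open part of $P$, with an equivariant submersion to a smooth toric variety for that torus, such that the toric boundary and $D$ have the same inverse image. The toric coordinates are again of the form $\tau_ie_i$. Therefore any two unfoldings agree locally, up to multiplying total space and base by a torus. In particular, near a given point of $P$ we may drop torus factors and assume that it lies over $0\in B=\C^r$.

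A projective regular subdivision $\Sigma$ of $\R^R_{\ge0}$ gives a toric modification $B_\Sigma\to B$; see \cite{KKMS}. The quotient $P_\Sigma=[(\cP\times_BB_\Sigma)/T]$ is again a conformal compactification of $M$, by \eqref{unfold}.

We say that $\bar L\subset P$ \emph{meets the strata properly} if it meets each stratum of $D$ of codimension $r$ in dimension at most $n-r$. Over such a stratum, a fibre of $p$ is a $(\C^\times)^r$-bundle. So the condition means that the inverse image of $\bar L$ in $\cP$ has fibres of dimension at most $n$ over $B$. The next lemma is a standard toroidal argument; compare \cite{AK,T}.

\begin{lem}\label{proper}
Suppose that $P$ is a variety, and let $L_t$ be an algebraic family of Lagrangian subvarieties of $M$ over an irreducible base, possibly a point. There is a $\Sigma$ such that, for general $t$, the closure of $L_t$ in $P_\Sigma$ meets the strata properly.
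\end{lem}

\begin{proof}
Resolve the closure of the family so that $D$ pulls back to a divisor with simple normal crossing support. The general fibre $Y_t$ is then a resolution of $\bar L_t$ of the same kind. The orders of vanishing of the $D_i$ map the cone of each stratum of $Y_t$ linearly to $\R^R_{\ge0}$. These maps are finite in number and independent of $t$. Choose $\Sigma$ so that each image is a union of cones of $\Sigma$.

The induced subdivision defines a toroidal modification of $Y_t$ which maps onto the closure of $L_t$ in $P_\Sigma$. Each of its cones maps \emph{onto} a cone of $\Sigma$. Hence the inverse image of a stratum of codimension $r$ has codimension at least $r$.
\end{proof}

\section{Construction of gauges}\label{sec:gauges}

We describe weighted centers by inequalities. The notation $f\lesssim g$ means that $f\le Cg$ near the point under discussion, for some constant $C$. We write $f\approx g$, and call $f$ and $g$ equivalent, if also $g\lesssim f$.

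Let $p\colon Y\to B$ be a submersion of complex manifolds and $y_0\in Y$. Coordinates, vector fields and forms on $Y$ are relative to $B$. A \emph{base gauge} is a function $\mu=\max_i|g_i|^{c_i}$, where the finitely many holomorphic functions $g_i$ on $B$ vanish at $p(y_0)$ and the $c_i$ are positive rational numbers. A \emph{gauge} at $y_0$ is a function
\[
\rho=\max\bigl(\mu,\ |u_j|^{1/w_j}\ (w_j>0)\bigr),
\]
where $u_1,\dots,u_m$ are coordinates vanishing at $y_0$ and the \emph{weights} $w_j\ge0$ are rational. The weights are part of the data. Coordinates vanishing at $y_0$ are \emph{adapted} if they give an equivalent gauge with the same weights and the same $\mu$. Equivalent gauges have equivalent base gauges, as one sees by restricting to $u=0$.

A holomorphic germ $f$ has \emph{order $\ge c$} if $|f|\lesssim\rho^c$. For $c\le0$ this is no condition.

\begin{lem}\label{gauge}
Assume that $w_1\ge\dots\ge w_m$.
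\begin{enumerate}[\rm(i)]
\item The derivation $\partial/\partial u_j$ lowers the order by at most $w_j$. Expand $f=\sum f_\alpha u^\alpha$ in the coordinates of positive weight. Then $f$ has order $\ge c$ if and only if $|f_\alpha|\lesssim\mu^{c-\pair w\alpha}$ whenever $\pair w\alpha<c$.
\item If $f$ has order $\ge c$, then $df(y_0)$ lies in the span of the $du_j$ with $w_j\ge c$.
\item Let $v_1,\dots,v_j$ vanish at $y_0$ and have independent differentials there. If each $v_i$ has order $\ge w_i$, they are the first $j$ members of an adapted coordinate system.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ep>\rho(y)$ be small. In the fibre through $y$, take the polydisc centered at $y$ with radii $\ep^{w_j}$ for $w_j>0$ and a fixed small radius for $w_j=0$. On it $\rho\lesssim\ep$. Cauchy's inequalities, with $\ep$ decreasing to $\rho(y)$, give the first assertion of (i), and hence the bounds on the $f_\alpha$. The converse follows from Taylor's formula. If $w_j<c$, then $\partial f/\partial u_j$ has positive order and vanishes at $y_0$. This is (ii).

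For (iii), part (ii) allows us to complete the $v_i$ by some of the $u_l$ to coordinates $v_1,\dots,v_m$ with $v_i$ of order $\ge w_i$. Their gauge $\sigma$ satisfies $\sigma\lesssim\rho$. Suppose that $\sigma=o(\rho)$ along a sequence tending to $y_0$ on which $\rho>0$. Then $\mu=o(\rho)$. We show by ascending induction on $c>0$ that $u_l=o(\rho^c)$ when $w_l=c$. By (i) and the induction hypothesis, for $w_i=c$ we have
\[
v_i=\sum_{w_l=c}A_{il}u_l+o(\rho^c).
\]
The constant matrix $A$ is invertible, because by (ii) it is a diagonal block of a block triangular Jacobian. The induction step follows. We arrive at $\rho=o(\rho)$, which is absurd.
\end{proof}

A covariant tensor has order $\ge c$ if the coefficient of each $du_{j_1}\cdots du_{j_k}$ has order $\ge c-w_{j_1}-\dots-w_{j_k}$. By (i), this does not depend on the adapted coordinates, and $d$ does not lower the order.

Suppose now that $B$ is a neighborhood of $0=p(y_0)$ in $\C^r$ and that $\mu$ is \emph{monomial}, meaning that the $g_i$ are monomials. Choose $N>0$ with all $Nw_j\in\Z$. For $k\in\Z$, let $\cF_k$ be the sheaf of functions which locally satisfy $|f|\lesssim\rho^{k/N}$. By (i) and the usual description of integral closures of monomial ideals, $\cF_k$ is a coherent ideal generated by monomials in $b$ and $u$.

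Introduce a variable $s$. The monomials $b^as^{-k}$ with $a\in\Z_{\ge0}^r$ and $|b^a|\lesssim\mu^{k/N}$ span the coordinate ring of a normal toric variety $B'$. The algebra $\bigoplus_{k\in\Z}\cF_ks^{-k}$ is generated over $\cO_Y$ by this ring and by
\begin{equation}\label{rescale}
u_j'=s^{-Nw_j}u_j .
\end{equation}
Its spectrum $Y'$, the \emph{rescaling} of $Y$, is therefore the open part of $\C^m\times B'$ lying over $Y$. It depends only on $N$ and the class of $\rho$. The function $\rho/|s|^N$ extends continuously to $Y'$. Its zero set is the common zero set of the $\cF_ks^{-k}$ with $k>0$, and we call it the \emph{vertex}. For a function or tensor $f$, after shrinking $Y$,
\begin{equation}\label{order}
\text{$f$ has order $\ge k/N$}\iff\text{$s^{-k}f$ is holomorphic on $Y'$.}
\end{equation}
For the implication from right to left, evaluate at $s=\rho^{1/N}$. These points stay in a compact subset of $Y'$.

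\section{Reduction via finite projections}\label{sec:reduction}

In this section we encode a family of Lagrangians by symmetric tensors, and we state the three local theorems.

A \emph{Lagrangian family} consists of a submersion $p\colon\cM\to B$ of complex manifolds with $2n$-dimensional fibres, a relative symplectic form $\Omega$, a holomorphic function $\hbar$ on $B$, and a closed analytic set $\cL\subset\cM$ of pure codimension $n$. We require that all fibres of $\cL$ have dimension at most $n$, and that those over a dense open subset of $B$ be Lagrangian.

Let $z\in\cL$. A \emph{chart} at $z$ is a system of relative coordinates $(x,\xi)$ vanishing at $z$ with $\Omega=\sum d\xi_j\wedge dx_j$. It is \emph{generic} if $|\xi|\lesssim|x|$ on the fibre of $\cL$ through $z$. Equivalently, the kernel of $dx$ meets the tangent cone of that fibre only in $0$. Generic charts exist. Indeed, the projectivized cone has dimension $n-1$, while the Lagrangian subspaces containing a given line have codimension $n$ among all Lagrangian subspaces.

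In a generic chart, $\pi=(x,p)$ makes $\cL$ near $z$ a branched cover of an open set $Q\subset\C^n\times B$. Let $d(z)$ be the multiplicity at $z$ of the intersection cycle $\cL\cdot p^{-1}(p(z))$. We use the following classical fact \cite[\S\S11--12]{Ch}:
\begin{equation}\label{degree}
\parbox{62ex}{In any chart for which $\pi|_\cL$ is finite at $z$, its local degree is at least $d(z)$. Equality holds exactly when the chart is generic.}
\end{equation}

Put $d=d(z)$. The points of $\cL$ over a point of $Q$, repeated according to their local degrees, are covectors $\xi^{(1)},\dots,\xi^{(d)}$. Their power sums
\[
a_k=\sum_{i=1}^d(\xi^{(i)})^k\in\operatorname{Sym}^k\Omega^1_{Q/B}\qquad(1\le k\le d)
\]
are holomorphic. They determine the unordered branches, and do so continuously.

\begin{lem}\label{limit}
Consider $d$-valued one-forms on a polydisc whose power sums converge locally uniformly. If their branches are closed, so are the branches of the limit, at a general point.
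\end{lem}

\begin{proof}
Near a general point the limit consists of disjoint graphs with multiplicities. Take one of them, of multiplicity $m$. The sum of the $m$ branches approaching it is a closed holomorphic form, and it converges to $m$ times the given branch.
\end{proof}

Thus every fibre of $\cL$ is Lagrangian. The form $a_1$ is closed, so subtracting $a_1/d$ from $\xi$ gives another generic chart. It is \emph{centered}, meaning that $a_1=0$. A change of coordinates on $Q$, with the dual change of $\xi$, preserves both properties.

Assume that $\hbar(z)=0$, and fix a centered generic chart. A gauge $\rho$ on $Q$ at $\pi(z)$ is \emph{admissible} if
\[
\tfrac12\ge w_1\ge\dots\ge w_n\ge0,\qquad|\hbar|\lesssim\mu,\qquad\text{each $a_k$ has order $\ge k$.}
\]
Let $x$ be adapted coordinates and $\xi$ their conjugates. By Newton's identities the last condition is equivalent to
\begin{equation}\label{admissible}
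|\xi_j|\lesssim\rho^{1-w_j}\quad\text{on $\cL$, for all $j$.}
\end{equation}
The \emph{lift} of $\rho$ is the gauge on $\cM$ given by
\[
\trho=\max\bigl(\rho,\ |\xi_1|^{1/(1-w_1)},\dots,|\xi_n|^{1/(1-w_n)}\bigr).
\]
By Lemma~\ref{gauge}(i), its class does not depend on the adapted coordinates.

\begin{thm}\label{minimal}
There is an admissible gauge $\rho$ which is minimal in the following sense. The weights of any admissible $\sigma$ are lexicographically at least those of $\rho$, and if they are equal then $\trho\lesssim\tilde\sigma$.

The weights of $\rho$ depend only on the restrictions of the $a_k$ to the fibre through $\pi(z)$. For fixed $n$ and $d$, the weight vectors which arise contain no infinite strictly increasing sequence.
\end{thm}

\begin{thm}\label{comparison}
Let $\rho$ be admissible for one centered generic chart at $z$. Every other such chart has an admissible gauge $\sigma$ with the same weights and with $\tilde\sigma\approx\trho$.
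\end{thm}

It follows that the minimal weights $w$, and the class $\trho_z$ of the lifted minimal gauge, do not depend on the chart. They are also unchanged when $\Omega$ and $\hbar$ are multiplied by nonzero constants. We set
\[
\inv(z)=\bigl(d(z),1/w_1,\dots,1/w_n\bigr),\qquad 1/0=\infty,
\]
and order these vectors lexicographically. No infinite strictly decreasing sequence of them exists.

\begin{thm}\label{drop}
Let $\trho$ be the lifted minimal gauge at $z$. After shrinking $\cM$ around $z$, the following hold.
\begin{enumerate}[\rm(i)]
\item We have $\inv\le\inv(z)$ on $\cL\cap\{\hbar=0\}$. The locus of equality is $\{\trho=0\}$, and at each of its points $z'$ the germ of $\trho$ represents $\trho_{z'}$.
\item Suppose that the base gauge is equivalent to a monomial one. Let $\cM'\to B'$ be the rescaling by $\trho$, let $B''\to B'$ be a toric resolution, and put $\cM''=\cM'\times_{B'}B''$. Let $\cL''$ be the closure of the inverse image of $\cL$ over the open torus. Then $\cL''$ is a Lagrangian family for
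\[
\Omega''=s^{-N}\Omega,\qquad\hbar''=s^{-N}\hbar .
\]
At every point of $\cL''\cap\{\hbar''=0\}$ not lying over the vertex, the invariant is strictly smaller than $\inv(z)$.
\end{enumerate}
\end{thm}

\section{Proof of the main theorems}\label{sec:main}

We now deduce the theorems of the introduction from the local theorems and from one further result, Theorem~\ref{persistence} below. Theorems~\ref{minimal} and~\ref{drop} are proved in Section~\ref{sec:minimal}, Theorem~\ref{comparison} in Section~\ref{sec:comparison}, and Theorem~\ref{persistence} in Section~\ref{sec:persistence}.

\subsection{The basic modification}\label{basic}

Let $(P,H)$ be a conformal compactification in which $\bar L$ meets the strata properly, and suppose that $\bar L\cap H\ne\emptyset$. The inverse image $\cL$ of $\bar L$ in an unfolding is a Lagrangian family for $\Omega=\hbar\omega$. The torus preserves $\cL$ and multiplies $\Omega$ and $\hbar$ by constants. Torus factors play no part in the construction of the minimal gauge. Hence $\inv$ is a function on $\bar L\cap H$. By compactness and Theorem~\ref{drop}(i), it attains a maximum, on a closed set $Z$.

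We first check that the base gauges along $Z$ are monomial up to equivalence. Let $z$ lie over $Z$, with $p(z)=0\in\C^r$. For $\tau$ near $1$ in the torus, $\tau z$ is near $z$ and has the same invariant. Theorem~\ref{drop}(i) gives $\trho\circ\tau\approx\trho$ at $z$, and so $\mu\circ\tau\approx\mu$ at $0$. For each $c$, the ideal $\{g:|g|\lesssim\mu^c\}$ is therefore stable under all $\tau$ near $1$. Such an ideal is monomial: this is clear modulo each power of the maximal ideal, and Krull's intersection theorem applies. For sufficiently divisible $c$ its generators define a base gauge equivalent to $\mu$.

The weights are constant along $Z$, so one $N$ serves everywhere. By Theorem~\ref{drop}(i), the ideals $\cF_k$ of the gauges $\trho_z$ glue with the unit ideal off $Z$. They are $T$-invariant and descend to $P$. By GAGA for proper stacks \cite{PY} they are algebraic, and by compactness the algebra $\bigoplus\cF_ks^{-k}$ is generated in bounded degrees.

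Let $\cP'$ be the spectrum of this algebra over $\cP$, with the vertex removed, and put $T'=T\times\C^\times$. Then $P'=[\cP'/T']$ is the stack-theoretic Proj of $\bigoplus_{k\ge0}\cF_k$; see \cite{ATW,Q,W}. It is a proper Deligne--Mumford stack with projective coarse space, and $P'\to P$ is an isomorphism off $Z$.

Finitely many rescalings $\cM'\to B'$ and their translates cover the part of $\cP'$ over a neighborhood of $Z$. Away from $Z$ we take $B'=B\times\C^\times$. Once the torus factors are restored, all the $B'$ are toric varieties for $T'$, mapping birationally to $\C^{R+1}$ by $(b,s)$. Choose a projective regular subdivision $\Sigma$ of $\R_{\ge0}^{R+1}$ in which each of their cones is a union of cones. It induces toric resolutions $B''\to B'$ with $B''$ open in $B_\Sigma$. Let $\cP''$ be the closure of the graph of the rational map $\cP'\dashrightarrow B_\Sigma$, and put
\[
P''=[\cP''/T'].
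\]

Since $\cM'\to B'$ is smooth, $\cP''$ is locally $\cM'\times_{B'}B''$ with the vertex removed. So $\cP''\to B_\Sigma$ is a submersion, and $P''$ is a proper orbifold. The toric boundary pulls back to $P''\setminus M$, because $s=0$ implies $\hbar=s^N\hbar''=0$. The monomial $\hbar''$ is regular, and $\hbar''\omega=\Omega''$ is a relative symplectic form. By \eqref{unfold}, $P''$ is a conformal compactification of $M$, with $H''$ the divisor of $\hbar''$. We call $P''\to P$ a \emph{basic modification} for $L$.

\subsection{The compactification theorem}

We prove Theorem~\ref{compactification}, and with it Theorem~\ref{main}. By Lemma~\ref{proper} we may assume that $\bar L$ meets the strata properly. If it meets $H$, perform a basic modification.

Near $Z$ we apply Theorem~\ref{drop}(ii). Away from $Z$ the modification is a base change, which alters neither the fibres nor their invariants. Thus the new closure of $L$ again meets the strata properly, and all values of $\inv$ on its intersection with $H''$ are smaller than the old maximum. The maximum cannot decrease indefinitely. After finitely many basic modifications the intersection is empty. \qed

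\subsection{The theorem on families}\label{sub:families}

Let $S$ be a smooth connected variety and $0\in S$. Let $\tL\to S$ be smooth and projective, with a relative simple normal crossing divisor $\tD$. Let $\phi\colon\tL\setminus\tD\to M$ be a morphism which, on the general fibre, is a resolution of a Lagrangian subvariety $L_t$. Then $\phi^*\omega$ vanishes on the fibres. Contracting it with a lift of a vector field $v$ on $S$ gives a relative one-form $\kappa(v)$. We call these data a \emph{logarithmic deformation} if all the $\kappa(v)$ are sections of $\Omega^1_{\tL/S}(\log\tD)$.

Take the closure in $P\times S$ of the union of the general $L_t\times\{t\}$. We write $\lim_PL_t$ for its fibre over $0$.

\begin{thm}\label{persistence}
Let $P''\to P$ be a basic modification for $L$, and let $L_t$ be a logarithmic deformation. If $\lim_PL_t$ lies in the closure of $L$ in $P$, then $\lim_{P''}L_t$ lies in the closure of $L$ in $P''$.
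\end{thm}

We turn to Theorem~\ref{families}. After shrinking $S$, the family admits data $(\tL,\tD,\phi)$ as above. Condition (i) says that they form a logarithmic deformation.

Assume (i). By Lemma~\ref{proper}, choose $P$ in which the general $\bar L_t$ meets the strata properly. Then choose $0\in S$ general, so that also $\lim_PL_t=\bar L_0$. Perform basic modifications for $L_0$ until its closure misses $H^\sharp$. By Theorem~\ref{persistence}, $\lim_{P^\sharp}L_t$ misses $H^\sharp$. Since $P^\sharp$ is proper, so does the closure of $L_t$ for all $t$ in a dense Zariski open set. Hence $P^\sharp\setminus H^\sharp$ satisfies (ii).

Assume (ii). At a general point of any component of $\tD$, the map $\phi$ extends to a projective completion of the coarse space of $M_{\log}$. Its value lies in the closure of some general $L_t$, hence in that coarse space itself. After extracting a root of the equation of $\tD$, the map lifts holomorphically to a chart of $M_{\log}$. So $\phi^*\omega$ becomes logarithmic after extracting the root, and therefore was logarithmic before. Contracting it with lifts of $v$ tangent to $\tD$ gives (i). \qed

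\subsection{The conic theorem}

We prove Theorem~\ref{conic}. Let $P$ be the projective completion of $T^*X$. Here $D=H$ is smooth, so $\bar\La$ meets the strata properly. Perform basic modifications for $\La$ until its closure misses $H^\sharp$, and put $M_\La=P^\sharp\setminus H^\sharp$.

The dilations lift at each step. They preserve $\La$ and each boundary component, and they multiply $\omega$ by constants. Hence they preserve the ideals $\cF_k$, as well as the monomial ideals in the boundary divisors whose blow-ups give the toric modifications.

Let $L$ have its conic limit in $\La$, and let $\phi_1$ be a resolution of $L$. Consider $\phi_t=t\phi_1$ for $t\in\C$. Then $\phi^*\omega=dt\wedge\phi_1^*\lambda$, so that $\kappa(\partial_t)=\phi_1^*\lambda$. If $L$ has compact closure in $M_\La$, then so has $tL$ for all $t\ne0$. Theorem~\ref{families} shows that $\lambda|_L$ is logarithmic.

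Conversely, if $\lambda|_L$ is logarithmic, then $tL$ is a logarithmic deformation over $S=\C$. The set $\lim_PtL$ has pure dimension $n$. Its intersection with $H$ lies in $\bar L\cap H$, which has smaller dimension. So it is the closure of the conic limit, and it lies in $\bar\La$. By Theorem~\ref{persistence}, $\lim_{P^\sharp}tL$ misses $H^\sharp$. Hence $tL$ has compact closure in $M_\La$ for small $t\ne0$, and by dilation so has $L$. \qed

\section{The minimal gauge}\label{sec:minimal}

Here we prove Theorems~\ref{minimal} and~\ref{drop}. Fix a centered generic chart at $z$. The \emph{central fibre} is the fibre of $Q$ through $\pi(z)$. Given coordinates $x_1,\dots,x_n$, we say that a vector field has \emph{level $i$} if it annihilates $x_1,\dots,x_{i-1}$.

\begin{prop}\label{certificate}
There are coordinates $x$ on $Q$, vanishing at $\pi(z)$, and rational weights $\frac12\ge w_1\ge\dots\ge w_n\ge0$ with two properties. On the central fibre, each $a_k$ has order $\ge k$. For each $j$ with $w_j>0$ there is a congruence on $Q$ of the form
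\begin{equation}\label{congruence}
x_j\equiv\theta_1\cdots\theta_q\bigl(a_k(\theta_{q+1},\dots,\theta_{q+k})\bigr)\pmod{x_1,\dots,x_{j-1}},
\end{equation}
where $\theta_l$ is a vector field of level $i_l\le j$ and $\sum_lw_{i_l}=k-w_j$.
\end{prop}

\begin{proof}
Put $w_0=\frac12$. Suppose that $x_1,\dots,x_{j-1}$ and their positive weights have been found. Suppose also that they are completed by coordinates $u$ such that each $a_k$ has order $\ge k$ on the central fibre when all the $u$ receive weight $w_{j-1}$. For $j=1$ this holds because the chart is generic.

Consider the monomials $x^\alpha u^\beta dx^\gamma du^\delta$ which occur in the $a_k$ on the central fibre and have $(\beta,\delta)\ne0$. Let $w_j$ be the supremum of $0$ and the numbers
\begin{equation}\label{ratio}
\frac{k-\sum_{i<j}w_i(\alpha_i+\gamma_i)}{|\beta|+|\delta|}.
\end{equation}
This is the least common weight of the $u$ for which the orders remain $\ge k$. In particular $w_j\le w_{j-1}$. If $w_j=0$, we take the $u$ as the remaining coordinates, with weight zero, and stop.

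Suppose that $w_j>0$. Only finitely many positive numerators are possible in \eqref{ratio}, so the supremum is attained. Give all the $u$ weight $w_j$, and let $a_k^0$ be the part of $a_k$ of weight exactly $k$ on the central fibre. Some $a_k^0$ involves $u$ or $du$. We claim that
\begin{equation}\label{claim}
\text{the coefficients of some $a_k^0$ depend on $u$.}
\end{equation}

The $a_k^0$ are the power sums of the limit of the central fibre of $\cL$ under the weighted dilations. These dilations multiply $\Omega$ by constants. By Lemma~\ref{limit}, the branches $\sum\xi_i\,dx_i+\sum\eta_l\,du_l$ of the limit are closed. If \eqref{claim} fails, their coefficients are independent of $u$, and closedness makes every $\eta_l$ locally constant. The power sums of $\eta_l$ are then constant. They are also homogeneous of the positive weights $k(1-w_j)$, so they vanish. Thus $\eta=0$ and no $a_k^0$ involves $du$. This contradiction proves \eqref{claim}.

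Choose a monomial of some $a_k^0$ with $\beta_l>0$, and let $\beta^-$ be $\beta$ with $\beta_l$ lowered by one. Define
\[
x_j=\partial_x^\alpha\partial_u^{\beta^-}\bigl(a_k(\partial_x^\gamma\partial_u^\delta)\bigr)\Big|_{x_1=\dots=x_{j-1}=0},
\]
where the argument of $a_k$ is the indicated list of $k$ coordinate fields. This is a function of $u$ and $b$. It vanishes at $\pi(z)$, since $x^\alpha u^{\beta^-}dx^\gamma du^\delta$ has weight less than $k$. Its derivative in $u_l$ is nonzero there. The field $\partial_{x_i}$ has level $i$ and the fields $\partial_u$ have level $j$, so \eqref{congruence} holds. Replacing $u_l$ by $x_j$ does not affect orders on the central fibre, and the induction continues.
\end{proof}

Write $y$ for the coordinates of weight zero, and shrink $Q$ to a product of polydiscs. Expand
\[
a_k=\sum a_{k\alpha\gamma}(y,b)\,x^\alpha dx^\gamma,
\]
where $x^\alpha$ involves only coordinates of positive weight. Call $(k,\alpha,\gamma)$ \emph{deficient} if $\ell=k-\pair w{\alpha+\gamma}$ is positive. There are finitely many deficient indices, and their coefficients vanish on the central fibre.

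For each deficient index, choose finitely many Taylor coefficients $g(b)$ of $a_{k\alpha\gamma}$ at $y=0$ which generate the ideal of all its Taylor coefficients. By Krull's theorem, $a_{k\alpha\gamma}$ lies in the ideal they generate in $\cO_Q$. Taking the maximum over all these $g$, put
\begin{equation}\label{mu}
\mu=\max\bigl(|\hbar|,\ |g|^{1/\ell}\bigr),\qquad
\rho=\max\bigl(\mu,\ |x_j|^{1/w_j}\ (w_j>0)\bigr).
\end{equation}
The gauge $\rho$ is admissible by Lemma~\ref{gauge}(i).

\begin{lem}\label{rigid}
Let $\sigma$ be a gauge at an arbitrary point $q\in Q$, with weights $v_1\ge\dots\ge v_n$ and base gauge $\nu$. Assume that each $a_k$ has order $\ge k$ for $\sigma$. Then $v\ge w$ lexicographically. If $v=w$, then $x_j(q)=0$ whenever $w_j>0$, the coordinates $x-x(q)$ are adapted to $\sigma$, and $|g|\lesssim\nu^\ell$ near $p(q)$ for every $g$ in \eqref{mu}.
\end{lem}

\begin{proof}
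All orders refer to $\sigma$. Suppose that, for $i<j$, we have $v_i=w_i$ and $x_i$ has order $\ge w_i$. Suppose also that $w_j>0$ and $v_j\le w_j$. By Lemma~\ref{gauge}(iii), the functions $x_1,\dots,x_{j-1}$ begin an adapted system. A field of level $i\le j$ is a combination of the coordinate fields of that system with index at least $i$. So differentiating by it, or contracting with it, lowers the order by at most $v_i\le w_i$.

Now \eqref{congruence} shows that $x_j$ has order $\ge w_j$. Since $dx_1,\dots,dx_j$ are independent, Lemma~\ref{gauge}(ii) gives $v_j\ge w_j$. By induction $v\ge w$. In the case of equality, each $x_j$ has order $\ge w_j$, and the assertions about $x$ follow from Lemma~\ref{gauge}(iii).

In that case Lemma~\ref{gauge}(i) gives $|a_{k\alpha\gamma}|\lesssim\nu^\ell$ near $q$ for each deficient index. Let $\mathfrak a\subset\cO_{B,p(q)}$ be the ideal of germs bounded by a multiple of $\nu^\ell$, and $\mathfrak m$ the maximal ideal. Modulo $\mathfrak a+\mathfrak m^i$, the germ $a_{k\alpha\gamma}(y,\cdot)$ is a holomorphic function of $y$ with values in a finite-dimensional space. It vanishes near $y(q)$, hence on the whole polydisc. Thus $g\in\bigcap_i(\mathfrak a+\mathfrak m^i)=\mathfrak a$.
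\end{proof}

\begin{proof}[Proof of Theorem~\ref{minimal}]
Apply the lemma at $q=\pi(z)$ to an admissible $\sigma$. If $v=w$, then the coordinates $x$ are adapted to $\sigma$ and $\mu\lesssim\nu$. Hence $\trho\lesssim\tilde\sigma$.

The weights were computed on the central fibre alone. Given $d$ and $w_1,\dots,w_{j-1}$, formula \eqref{ratio} leaves only finitely many values of $w_j$ above any positive bound. So the entries of a lexicographically increasing sequence become constant one after another.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{drop}]
(i) Let $z'\in\cL$ be near $z$, with $\hbar(z')=0$. By \eqref{degree} we have $d(z')\le d$. If equality holds, the chart is generic at $z'$ and all $d$ branches pass through $z'$. Since $a_1=0$, this forces $\xi(z')=0$. Apply Lemma~\ref{rigid} to the minimal gauge at $z'$. We get $\inv(z')\le\inv(z)$, and equality implies $\trho(z')=0$.

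Conversely, let $z'\in\cM$ satisfy $\trho(z')=0$. Then $\hbar(z')=0$. The estimate \eqref{admissible} holds on a neighborhood of $z$. It shows that all branches pass through $z'$ and that the chart is generic there. So $d(z')=d$ and $\rho$ is admissible at $z'$. It is minimal there by Lemma~\ref{rigid}.

(ii) The functions $s^{-N\ell}g$ and $\hbar''$ are holomorphic on $B''$ by \eqref{order}. On $\cM''$ we have the coordinates
\[
x_j'=s^{-Nw_j}x_j,\qquad\xi_j'=s^{-N(1-w_j)}\xi_j,
\]
and $\Omega''=\sum d\xi_j'\wedge dx_j'$. Let $Q''$ be the corresponding base, with coordinates $x'$. The power sums of the transformed branches are $a_k''=s^{-Nk}a_k$, which are holomorphic by \eqref{order}. Hence $\cL''$ is a branched cover of $Q''$ of degree $d$ with $a_1''=0$. In particular, it is a Lagrangian family.

If $\theta$ has level $i$, then $s^{Nw_i}\theta$ is a holomorphic field on $Q''$ of level $i$, because the weights decrease. Multiplying \eqref{congruence} by $s^{-Nw_j}$ therefore gives a congruence of the same kind for $x'$ and $a_k''$, valid on all of $Q''$. The deficient coefficients of $a_k''$ are the $s^{-N\ell}a_{k\alpha\gamma}$, with $y$ in the same polydisc as before. So Lemma~\ref{rigid} holds on $Q''$, with $s^{-N\ell}g$ in place of $g$.

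Let $z''\in\cL''$ satisfy $\hbar''(z'')=0$ and $\inv(z'')\ge\inv(z)$. As in (i), we find that $d(z'')=d$, that the chart is generic at $z''$, and that $\xi'(z'')=0$. By Lemma~\ref{rigid} the weights at $z''$ equal $w$. The same lemma shows that the $x_j'$ of positive weight and all the $s^{-N\ell}g$ vanish at $z''$. Thus $\trho/|s|^N$ vanishes at $z''$, which therefore lies over the vertex.
\end{proof}

\section{Comparison of two projections}\label{sec:comparison}

This section contains the proof of Theorem~\ref{comparison}. It does not use Section~\ref{sec:minimal}. Let $(x,\xi)$ be a centered generic chart, with $x$ adapted to the admissible gauge $\rho$. Let $(X,\Xi)$ be a second centered generic chart, with base $Q_1$. Split the indices into
\[
I=\{j:w_j=\tfrac12\},\qquad J=\{j:w_j<\tfrac12\}.
\]

We begin with the tangent cone $C$ at $z$ of the central fibre of $\cL$. Its $k$-th power sum consists of the monomials $x^\alpha dx^\gamma$ of $a_k$ on that fibre with $|\alpha|=|\gamma|=k$. These have weight at least $k$, so they involve only indices in $I$. Consequently
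\begin{equation}\label{cone}
C=\{(x,\xi):(x_I,\xi_I)\in C_I,\ \xi_J=0\}
\end{equation}
for a cone $C_I$.

\begin{lem}\label{sequence}
Consider a sequence in $\cL$ tending to $z$, along which $\ep=\rho$ is positive, $\mu=o(\ep)$, and $x_j=o(\ep^{w_j})$ for $j\in J$. Then a subsequence of $\ep^{-1/2}(x_I,\xi_I)$ converges to a nonzero point of $C_I$.
\end{lem}

\begin{proof}
Eventually $\max_{j\in I}|x_j|=\ep^{1/2}$. By \eqref{admissible}, a subsequence converges to some $(\bar x_I,\bar\xi_I)$ with $\bar x_I\ne0$.

The coefficient of $dx_I^\gamma$ in $a_k$ has order $\ge k/2$. Expand it as in Lemma~\ref{gauge}(i). Along the sequence it equals its part of degree $k$ in $x_I$ alone, taken on the central fibre, plus $o(\ep^{k/2})$. So the power sums of the $\ep^{-1/2}\xi_I^{(i)}$ converge to those of $C_I$ over $\bar x_I$. Hence $(\bar x_I,\bar\xi_I)\in C_I$.
\end{proof}

We next find a common section for the two projections. Let $K$ be the kernel of $dX$ at $z$. It is Lagrangian, and $K\cap C=0$. By \eqref{cone}, $C$ contains the isotropic subspace $V=\{x_I=0,\ \xi=0\}$, so $K\cap V=0$. The image of $K\cap V^\perp$ in $V^\perp/V$ is Lagrangian, hence transverse to the graph of a general symmetric matrix $A$. Put
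\[
\eta_I=\xi_I-Ax_I,\qquad\eta_J=\xi_J,\qquad\Gamma=\{\eta=0\}.
\]
Then $(x,\eta)$ is a chart adapted to $\trho$, and $\Gamma$ is transverse to $K$. Thus $\Gamma$ maps isomorphically to $Q_1$.

Change coordinates on $Q_1$, and dually change $\Xi$, so that $X=x$ on $\Gamma$. Then
\begin{equation}\label{X}
X=x+E\eta
\end{equation}
for a holomorphic matrix $E$. Until the end of this section, orders refer to $\trho$. Every $\eta_j$ has order $\ge\frac12$, so $X_j$ has order $\ge w_j$. By Lemma~\ref{gauge}(iii), the coordinates $(X,\eta)$ are adapted to $\trho$.

In the second chart, $\Gamma$ is the graph of a closed one-form. Subtracting this form from $\Xi$ gives a chart $(X,\zeta)$ with $\zeta=0$ on $\Gamma$. The form $\zeta\,dX-\eta\,dx$ is closed and vanishes at all points of $\Gamma$. It is therefore $dG$ for some $G$ in the square of the ideal $(\eta)$. Both $G$ and $\eta\,dx$ have order $\ge1$, and hence so has $\zeta\,dX$. Reading this in the adapted coordinates $(X,\eta)$, we obtain
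\begin{equation}\label{zeta}
|\zeta_j|\lesssim\trho^{\,1-w_j}.
\end{equation}

Define a gauge on $Q_1$ by $\sigma=\max\bigl(\mu,\ |X_j|^{1/w_j}\ (w_j>0)\bigr)$. We have $\sigma\lesssim\trho$. We claim that
\begin{equation}\label{reverse}
\trho\lesssim\sigma\quad\text{on $\cL$.}
\end{equation}
On $\cL$ we have $\trho\approx\rho$. If \eqref{reverse} fails, there is a sequence in $\cL$ tending to $z$ along which $\ep=\rho>0$ and $\sigma=o(\ep)$. Then $\mu=o(\ep)$, and for $j\in J$ equation \eqref{X} gives
\[
x_j=X_j+O(\ep^{1/2})=o(\ep^{w_j}).
\]
Lemma~\ref{sequence} provides a nonzero limit $(\bar x_I,\bar\xi_I)\in C_I$. Along the same subsequence, $\ep^{-1/2}\eta$ tends to $\bar\eta=(\bar\xi_I-A\bar x_I,0)$. Since $X_I=o(\ep^{1/2})$, equation \eqref{X} yields
\[
\bar x_I+(E(z)\bar\eta)_I=0 .
\]
Put $\bar x_J=-(E(z)\bar\eta)_J$ and $\bar\xi_J=0$. The nonzero vector $(\bar x,\bar\xi)$ lies in $K$ by construction and in $C$ by \eqref{cone}. This is impossible, and \eqref{reverse} is proved.

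By \eqref{zeta} and \eqref{reverse}, we have $|\zeta_j|\lesssim\sigma^{1-w_j}$ on $\cL$. The mean of $\zeta_j$ over the branches satisfies the same bound on $Q_1$. Since the second chart is centered, $\Xi_j$ is $\zeta_j$ minus this mean. Therefore $|\Xi_j|\lesssim\sigma^{1-w_j}$ on $\cL$, and $\sigma$ is admissible. Moreover $\Xi_j$ has order $\ge1-w_j$ on $\cM$. By Lemma~\ref{gauge}(iii), the coordinates $(X,\Xi)$ are adapted to $\trho$. This says that $\tilde\sigma\approx\trho$. \qed

\section{The theorem on logarithmic deformations}\label{sec:persistence}

It remains to prove Theorem~\ref{persistence}. We keep the notation of subsections~\ref{basic} and~\ref{sub:families}. Let $\cN\subset\cP\times S$ be the inverse image of the closure of the family $L_t$, and let $(z,0)\in\cN$. By hypothesis, the fibre of $\cN$ over $0\in S$ lies in $\cL$.

Take a centered generic chart for $\cL$ at $z$, independent of $t$. Near $(z,0)$ it makes $\cN$ a branched cover of $Q\times S$, of some degree $m$. Let $c_1,\dots,c_m$ be its power sums. It is enough to show that
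\begin{equation}\label{goal}
\text{the tensors $s^{-Nk}c_k$ are holomorphic on $Q''\times S$ for $t$ near $0$.}
\end{equation}
Indeed, the closure of the transformed family is then the cover with these power sums, and its branches vary continuously. At $t=0$ they lie in $\cL''$ over the open torus, and hence everywhere.

If $z$ does not lie over $Z$, then $s$ is invertible and \eqref{goal} is clear. So let $z$ lie over $Z$. Let $\rho$ be the minimal gauge of $\cL$ at $z$, with a monomial base gauge. By \eqref{order}, we must show that $c_k$ has order $\ge k$ for $\rho$, regarded as independent of $t$. This holds for the restriction to $t=0$, because the branches then satisfy \eqref{admissible}.

Choose local coordinates $t$ on $S$ at $0$, and write $c_k=\sum_lt^lc_{k,l}$. For $j\ge1$ put
\[
\rho_j=\max\bigl(\rho,|t|^{j/m}\bigr),
\]
a gauge on $Q\times S$ over $B\times S$ with monomial base gauge. By Cauchy's inequalities in $t$, the following are equivalent:
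\begin{equation}\label{step}
\begin{gathered}
\text{each $c_k$ has order $\ge k$ for $\rho_j$;}\\
\text{each $c_{k,l}$ has order $\ge k-m|l|/j$ for $\rho$.}
\end{gathered}
\end{equation}
They hold for $j=1$, since $k\le m$.

\begin{lem}\label{trace}
If \eqref{step} holds for $j$, then every $\partial c_k/\partial t_i$ has order $\ge k$ for $\rho_j$.
\end{lem}

\begin{proof}
Put $\kappa=\kappa(\partial/\partial t_i)$. Since $\hbar\omega=\sum d\xi\wedge dx$ in a chart independent of $t$, each branch satisfies $\partial\xi/\partial t_i=\hbar\kappa$ at a general point.

Let $Q'\to B'$ be the rescaling of $Q\times S$ by $\rho_j$. By hypothesis, the branches $\xi'=s^{-N}\xi$ define a branched cover $\cN'$ of $Q'$. We have
\begin{equation}\label{derivative}
s^{-Nk}\frac{\partial c_k}{\partial t_i}=k\,(s^{-N}\hbar)\sum_{\text{branches}}(\xi')^{k-1}\kappa .
\end{equation}
The left side is holomorphic where $s\ne0$, and $Q'$ is normal. So it suffices to bound the right side near a general point of each component of $\{s=0\}$. The factors $s^{-N}\hbar$ and $\xi'$ are bounded.

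Near such a point $B'$ is smooth, and the component is defined by a coordinate $b_1'$ of $B'$. Each sheet of the normalization of $\cN'$ is obtained by extracting a root $u$ of $b_1'$. Since $\tL$ is projective over $S$, the meromorphic map from this sheet to $\tL$ is holomorphic at a general point of $\{u=0\}$.

Lift $\kappa$ locally on $\tL$ to an absolute logarithmic form. Its pull-back is a combination, with holomorphic coefficients, of $du/u$, the differentials of the other coordinates of $B'$, and the $dx'$. Only the $dx'$ survive in the relative form. So $\kappa$ has bounded coefficients on each branch. Hence \eqref{derivative} is holomorphic, and \eqref{order} gives the lemma.
\end{proof}

Assume \eqref{step} for $j$. By the lemma, for $l\ne0$ the tensor $c_{k,l}$ has order $\ge k-m(|l|-1)/j$. If $|l|\le j+1$, then
\[
\frac{|l|-1}{j}\le\frac{|l|}{j+1}.
\]
If $|l|>j+1$, then $k-m|l|/(j+1)<0$ and there is nothing to check. Thus \eqref{step} holds for $j+1$, and by induction for all $j$.

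Letting $j$ tend to infinity, we find that every monomial of every $c_{k,l}$ has order $\ge k$. The ideals $\cF_k$ are monomial, so $c_k$ itself has order $\ge k$ for $\rho$. This proves \eqref{goal} and the theorem. \qed

\section{Open problems}\label{sec:problems}

We close with some questions which our method leaves open. The first comes from the use of weighted blow-ups.

\begin{problem}
Can the log extension in Theorem~\ref{main} be chosen to be a smooth variety?
\end{problem}

Condition \eqref{conformal} says that $\omega$ grows at the same rate in all logarithmic directions. This fails for the obvious compactification of $T^*X\times(\C^\times)^{2k}$, the phase space of mixed differential and $q$-difference equations.

\begin{problem}
Does Theorem~\ref{main} hold for every symplectic variety which has a smooth Poisson compactification?
\end{problem}

Applying Theorem~\ref{main} to $L_1\cup L_2$, we obtain a rational intersection number for the compact closures of any two Lagrangian subvarieties.

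\begin{problem}
Is this number independent of the log extension, provided that both closures meet the strata properly? Does it compute the Euler characteristic of $\operatorname{Ext}$ between corresponding holonomic systems?
\end{problem}

The main remaining task is to pass from supports to systems. Together with \cite{KV}, a solution of the next problem would give a microlocal description of regular holonomic systems on a compact Lagrangian.

\begin{problem}
Quantize $M_\La$, and describe the regular holonomic $\mathcal D_X$-modules with characteristic variety in $\La$ in terms of compactly supported modules over this quantization. Does the codimension-three theorem hold along the boundary?
\end{problem}

\begin{thebibliography}{KKMS}

\bibitem[AK]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent. Math. \textbf{139} (2000).

\bibitem[ATW]{ATW} D.~Abramovich, M.~Temkin and J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024).

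\bibitem[Bi]{Bi} T.~Bitoun, \emph{On the $p$-supports of a holonomic $\mathcal D$-module}, Invent. Math. \textbf{215} (2019).

\bibitem[Ch]{Ch} E.~M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem[KK]{KK} M.~Kashiwara and T.~Kawai, \emph{On holonomic systems of microdifferential equations III}, Publ. Res. Inst. Math. Sci. \textbf{17} (1981).

\bibitem[KV]{KV} M.~Kashiwara and K.~Vilonen, \emph{Microdifferential systems and the codimension-three conjecture}, Ann. of Math. \textbf{180} (2014).

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Ko]{Ko} M.~Kontsevich, \emph{Holonomic $\mathcal D$-modules and positive characteristic}, Jpn. J. Math. \textbf{4} (2009); arXiv:1010.2908.

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv:2402.07343.

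\bibitem[LMPZ]{LMPZ} S.~Lapointe, M.~Matviichuk, B.~Pym and B.~Zupancic, \emph{Weighted blowups and 3d Poisson desingularizations}, arXiv:2604.16698.

\bibitem[Mc]{Mc} M.~McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[N]{N} O.~Neto, \emph{Blow up for a holonomic system}, Publ. Res. Inst. Math. Sci. \textbf{29} (1993).

\bibitem[PY]{PY} M.~Porta and T.~Y. Yu, \emph{Higher analytic stacks and GAGA theorems}, Adv. Math. \textbf{302} (2016).

\bibitem[Q]{Q} M.~H. Quek, \emph{Logarithmic resolution via weighted toroidal blow-ups}, Algebr. Geom. \textbf{9} (2022).

\bibitem[R]{R} Z.~Ran, \emph{Deformations of log-Lagrangian submanifolds of Poisson manifolds}, arXiv:1311.2656.

\bibitem[T]{T} J.~Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. \textbf{129} (2007).

\bibitem[W]{W} J.~W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

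\end{thebibliography}

\end{document}
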